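\documentclass[11pt]{article}
\usepackage[a4paper, margin=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\dimh}{\dim_{\mathcal H}}
\newcommand{\HH}{\mathbb H}
\newcommand{\Sp}{\mathbb S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\DS}{\mathrm{DS}}
\newcommand{\dA}{\delta_{\mathrm{Ap}}}
\newcommand{\dS}{\delta_{\mathrm{Sch}}}
\newcommand{\eps}{\varepsilon}

\title{\sc On the dimension spectrum of Kleinian sphere packings}
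\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study which numbers occur as the Hausdorff dimension of the residual set of a Kleinian packing of the $d$-sphere. These packings are rigid, so only countably many numbers occur. We prove for every $d\geq2$ that they leave no gaps: their closure is an interval with right endpoint $d$. The same is true for superintegral packings, and for the volume entropies of compact hyperbolic $(d+1)$-manifolds with totally geodesic boundary. For $d=2$ all three intervals contain $[\dA,2]$, where $\dA=1.3056\ldots$ is the dimension of the Apollonian gasket, and every number in $[\dA,2)$ is the dimension of a circle packing with integer curvatures. Polyhedral circle packings behave differently. We show that the supremum of their dimensions is Doyle's constant $\dS<2$ for classical Schottky groups, and that their dimensions are dense in $[\dA,\dS]$. The proofs use comparison with explicit positive eigenfunctions of the Laplacian.
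\end{abstract}

\section{Introduction}
A {\em packing} of the sphere $\Sp^d$, $d\geq2$, is a collection $\cP$ of at least three pairwise disjoint open round balls whose union is dense. This paper concerns the residual set and its Hausdorff dimension,
\[
J(\cP)=\Sp^d\setminus\bigcup_{B\in\cP}B\mbox{\qquad and\qquad}\delta(\cP)=\dimh J(\cP).
\]
Following Kapovich and Kontorovich \cite{KK}, we call $\cP$ {\em Kleinian} if $J(\cP)$ is the limit set of a geometrically finite group of isometries of $\HH^{d+1}$. If the group can be taken to be convex cocompact, we call $\cP$ {\em convex cocompact}. The best known Kleinian packing is the Apollonian circle packing, whose dimension is $\dA=1.305686\ldots$, see \cite{VW}.

The {\em dimension spectrum} of a class $\mathfrak C$ of packings is the set
\[
\DS(\mathfrak C)=\{\delta(\cP)\colon\cP\in\mathfrak C\}.
\]
Arbitrary packings are flexible, and Wilker \cite{Wi} showed that the exponents of convergence of disc packings form an interval. Kleinian packings are rigid, by the theorem of Mostow and Prasad, and up to M\"obius transformations there are only countably many. For these the problem is to describe the closure of the dimension spectrum. The number $\delta(\cP)(d-\delta(\cP))$ is the bottom of the Laplace spectrum of the associated hyperbolic orbifold, so this is a case of Sarnak's problem \cite{Sa} of describing the bass notes of a family of locally symmetric spaces.

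The dimensions of individual packings have been computed with great accuracy, see for instance \cite{DL,Mc3,VW}. Growth rates of general subgroups of hyperbolic groups are studied in \cite{CLWY}, but their limit sets need not come from packings. Entropies of subsurfaces of a hyperbolic surface are studied in \cite{BP}. As far as we are aware, it was not known for any $d\geq2$ whether the dimensions of Kleinian packings are dense in some interval. We will see that they have no gaps at all.

The {\em superpacking} of $\cP$ is the orbit of the spheres $\partial B$, $B\in\cP$, under the group generated by the inversions in these spheres. A packing $\cQ$ is {\em drawn from} the superpacking if the boundary of each of its balls belongs to this orbit.

\begin{theorem}\label{thm:main}
Let $\cP$ be a Kleinian packing of $\Sp^d$, with $d\geq2$.
\begin{enumerate}[(i)]
\item Every number in $[\delta(\cP),d]$ is a limit of dimensions of Kleinian packings drawn from the superpacking of $\cP$. These can be taken convex cocompact if $\cP$ is convex cocompact.
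\item Every number in $[\delta(\cP),d)$ is the dimension of a packing drawn from the superpacking of $\cP$.
\end{enumerate}
\end{theorem}

A packing is {\em superintegral} if, after a suitable stereographic projection, all spheres in its superpacking have integer curvature \cite{KN}. The Apollonian packing is superintegral \cite{GLMWY}. Superintegral Kleinian packings exist for every $d$ by \cite{KK}, and convex cocompact ones exist for every $d$ by \cite{Mi}.

\begin{corollary}\label{cor:interval}
Let $d\geq2$ and let $\mathfrak C$ be one of the following classes:
\begin{enumerate}[(a)]
\item the Kleinian packings of $\Sp^d$,
\item the superintegral Kleinian packings of $\Sp^d$,
\item the convex cocompact packings of $\Sp^d$.
\end{enumerate}
Then the closure of $\DS(\mathfrak C)$ is the nontrivial interval $[\inf\DS(\mathfrak C),d]$.
\end{corollary}

In case (c), $\DS(\mathfrak C)$ is the set of volume entropies of compact hyperbolic $(d+1)$-manifolds with nonempty totally geodesic boundary. So these entropies are dense in an interval, although the volumes of the same manifolds form a well-ordered set. For circle packings we obtain an explicit interval.

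\begin{theorem}\label{thm:plane}
For $d=2$, the closure of $\DS(\mathfrak C)$ contains $[\dA,2]$ in each of the cases (a), (b) and (c). Moreover, every number in $[\dA,2)$ is the dimension of a circle packing all of whose curvatures are integers.
\end{theorem}

Going below $\dA$ would require a packing whose residual set has smaller dimension than the Apollonian gasket. That the Apollonian packing is extremal is a conjecture going back to Melzak \cite{Me}, which we neither use nor address.

Each convex polyhedron determines a Kleinian circle packing, called a {\em polyhedral packing} by Kontorovich and Nakamura \cite{KN}. The construction is recalled in Section \ref{sec:poly}; the tetrahedron gives the Apollonian packing. Let $\dS$ be the supremum of the dimensions of the limit sets of classical Schottky groups acting on $\Sp^2$. Doyle \cite{Do}, answering a question of Phillips and Sarnak \cite{PS}, proved that $\dS<2$.

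\begin{theorem}\label{thm:poly}
If $\mathfrak C$ is the class of polyhedral packings, then
\[
\overline{\DS(\mathfrak C)}\cap[\dA,2]=[\dA,\dS].
\]
\end{theorem}

To prove Theorem \ref{thm:main} we cut a hyperbolic manifold of finite volume along totally geodesic hypersurfaces, and glue it back one hypersurface at a time. In a suitable finite cover each gluing has little effect on the bottom of the spectrum. Interpolation by many small modifications was used for regular graphs by Alon and Wei \cite{AW}, and for covers of hyperbolic surfaces by Magee \cite{Ma}. To reach a prescribed value we use a nested sequence of break points, a technique developed for continued fractions by Kesseb\"ohmer and Zhu \cite{KZ}, see also Chitanga, Lemmens and Nussbaum \cite[Section 3]{CLN}. Passing to covers destroys the property of being generated by reflections, so Theorem \ref{thm:poly} needs a separate argument. It combines a variant of a theorem of Brooks \cite{Br} with the fact that the bass note of a reflection group is determined locally.

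\section{Preliminaries}
We write $\HH=\HH^{d+1}$ and identify its boundary with $\Sp^d$. Discrete groups may contain torsion and may reverse orientation. All those that we consider are contained in finitely generated linear groups, so they are virtually torsion-free. Such a group is geometrically finite if and only if the $1$-neighbourhood of its convex core has finite volume \cite{Bo}.

For a discrete group $\Gamma$, let $\delta(\Gamma)$ be its critical exponent, and let $\lambda(\Gamma)$ be the infimum of the Rayleigh quotients
\[
\cR(f)=\frac{\int|\nabla f|^2}{\int f^2}
\]
of nonzero compactly supported Lipschitz functions $f$ on $\HH/\Gamma$. Neither number changes on passing to a subgroup of finite index. Put $\ell(s)=s(d-s)$ for $s\geq d/2$, and $\ell(s)=d^2/4$ for $s\leq d/2$. The following results are due to Sullivan \cite{Su1,Su2}.

\begin{theorem}\label{thm:sullivan}
We have $\lambda(\Gamma)=\ell(\delta(\Gamma))$. If $\Gamma$ is non-elementary and geometrically finite, then $\delta(\Gamma)$ is the Hausdorff dimension of its limit set, and $\delta(\Gamma)<d$ unless $\Gamma$ is a lattice.
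\end{theorem}

In particular, $\Gamma'\subseteq\Gamma$ implies $\lambda(\Gamma')\geq\lambda(\Gamma)$. Lower bounds for Rayleigh quotients will come from the following classical comparison with a positive function.

\begin{lemma}\label{lem:positive}
Let $U$ be an open subset of a Riemannian manifold, and let $\varphi>0$ be a smooth function on $U$ with $-\Delta\varphi\geq\mu\varphi$. Then $\cR(f)\geq\mu$ for every nonzero Lipschitz function $f$ with compact support in $U$.
\end{lemma}
\begin{proof}
We have $|\nabla f|^2-\langle\nabla\varphi,\nabla(f^2/\varphi)\rangle=\varphi^2|\nabla(f/\varphi)|^2\geq0$ almost everywhere. Integration by parts gives $\int|\nabla f|^2\geq\int(-\Delta\varphi)f^2/\varphi\geq\mu\int f^2$.
\end{proof}

\begin{lemma}\label{lem:eigen}
Let $\rho$ be the distance to a hyperplane in $\HH$, and let $h$ be the distance from a point of an open horoball to its boundary. Then $(\cosh\rho)^{1-d}$ on $\HH$, and $e^h$ on the horoball, are smooth solutions of $-\Delta\varphi=(d-1)\varphi$.
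\end{lemma}
\begin{proof}
We may take $\rho$ to be the signed distance. On functions of $\rho$ the Laplacian is $\partial_\rho^2+d\tanh\rho\,\partial_\rho$, so for $\varphi=(\cosh\rho)^{-a}$ we get
\[
-\Delta\varphi=\left(a(d-a)\tanh^2\rho+a\cosh^{-2}\rho\right)\varphi.
\]
Now take $a=d-1$. For the horoball $\{t>1\}$ in the upper half-space we have $e^h=t$, and $-\Delta t=(d-1)t$.
\end{proof}

We also need the standard IMS localisation formula, see \cite[Section 3.1]{CFKS}.

\begin{lemma}\label{lem:ims}
Let $(\chi_i)$ be a locally finite family of Lipschitz functions with $\sum_i\chi_i^2=1$ and $\sum_i|\nabla\chi_i|^2\leq\eps$ almost everywhere. For each nonzero compactly supported Lipschitz function $f$ there is an $i$ such that $\chi_if\neq0$ and $\cR(\chi_if)\leq\cR(f)+\eps$.
\end{lemma}
\begin{proof}
As $\sum_i\chi_i\nabla\chi_i=0$, we have $\sum_i|\nabla(\chi_if)|^2=|\nabla f|^2+f^2\sum_i|\nabla\chi_i|^2$. Hence
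\[
\sum_i\int|\nabla(\chi_if)|^2\leq(\cR(f)+\eps)\sum_i\int(\chi_if)^2.\qedhere
\]
\end{proof}

The proof involves no integration by parts, so the lemma also holds on a domain with boundary.

\section{Cutting along one orbit of hyperplanes}
In this section and the next we fix a Kleinian packing $\cP$ of $\Sp^d$ and a geometrically finite group $\Gamma$ with limit set $J(\cP)$. Each ball $B\in\cP$ spans an open half-space in $\HH$, bounded by a hyperplane $H_B$. The complement $\Omega$ of these half-spaces is the convex hull of $J(\cP)$. Write $r_H$ for the reflection in a hyperplane $H$.

The hyperplanes $H_B$ are pairwise disjoint and form a locally finite family, so their reflections generate a discrete group $W$ with fundamental domain $\Omega$. The group $\Gamma$ preserves $\Omega$ and normalises $W$. Thus $G=W\rtimes\Gamma$ is discrete and $\HH/G=\Omega/\Gamma$. It follows that $G$ is a lattice, which is cocompact if $\Gamma$ is convex cocompact. Let
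\[
\cA=\{gH_B\colon g\in G,\ B\in\cP\}.
\]
These are the walls of the tiling of $\HH$ by copies of $\Omega$. They are pairwise disjoint, they form a locally finite family, and their boundaries make up the superpacking. Note that $r_H\in G$ for all $H\in\cA$.

Choose a $G$-invariant family of open horoballs with disjoint closures, such that $G$ acts cocompactly on the complement $X$ of their union. The family is empty if $G$ is cocompact. Let $h(x)=\mathrm{dist}(x,X)$. Every hyperplane meets $X$, so $\cA$ consists of finitely many $G$-orbits. The stabiliser of $H\in\cA$ acts on $H$ with finite covolume, because the $1$-neighbourhood of $\Omega/\Gamma$ has finite volume and contains a collar of each boundary component.

Given $\cS\subseteq\cA$, an {\em $\cS$-chamber} is a component $C$ of the complement in $\HH$ of the hyperplanes in $\cS$. It is open and convex, and its boundary is a union of hyperplanes from $\cS$, which we call its {\em faces}. Each face cuts off an open ball in $\Sp^d$ on the side away from $C$. These balls are pairwise disjoint. We denote the complement of their union by $J_C$, and put
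\[
\delta(C)=\dimh J_C\mbox{\qquad and\qquad}\lambda(C)=\ell(\delta(C)).
\]
As $J_C$ contains a $(d-1)$-sphere and $d-1\geq d/2$, we have
\begin{equation}\label{eq:range}
d-1\leq\delta(C)\leq d\mbox{\qquad and\qquad}\lambda(C)\leq d-1.
\end{equation}

\begin{lemma}\label{lem:chamber}
Let $G'\subseteq G$ be torsion-free of finite index, and let $\cS\subseteq\cA$ be $G'$-invariant. Then there are finitely many $G'$-orbits of $\cS$-chambers. If $C$ is an $\cS$-chamber with stabiliser $\Gamma_C$ in $G'$, then $\Gamma_C$ is geometrically finite with limit set $J_C$, and $\lambda(\Gamma_C)=\lambda(C)$. If $\cS\neq\emptyset$, then $J_C$ is the residual set of a Kleinian packing, which is convex cocompact if $G$ is cocompact.
\end{lemma}
\begin{proof}
For $\cS=\emptyset$ we have $C=\HH$ and $\Gamma_C=G'$, and the claims are clear. Suppose that $\cS\neq\emptyset$. A hyperplane in $\cS$ together with one of its two sides determines a chamber. Since $\cS/G'$ is finite, there are finitely many $G'$-orbits of chambers, and finitely many $\Gamma_C$-orbits of faces of $C$. For the same reason the stabiliser of a face in $\Gamma_C$ has index at most two in its stabiliser in $G'$, so it acts on that face with finite covolume. Also $C/\Gamma_C$ embeds in $\HH/G'$. Hence the $1$-neighbourhood of $C$ has finite volume modulo $\Gamma_C$, and $\overline C/\Gamma_C$ is compact if $G$ is cocompact.

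The limit set $\Lambda$ of $\Gamma_C$ lies in $J_C$, as $\Gamma_C$ preserves $C$. Its convex hull therefore lies in $\overline C$. So $\Gamma_C$ is geometrically finite, and it is convex cocompact if $G$ is cocompact. Moreover, $\Lambda$ contains the boundary sphere of every face.

Being a proper limit set, $\Lambda$ is nowhere dense. If $J_C$ had an interior point, it would contain a small ball that lies in the domain of discontinuity and is disjoint from its other $\Gamma_C$-translates. The half-space spanned by this ball would embed in $C/\Gamma_C$, which has finite volume. Thus the balls cut off by the faces have dense union. There are at least three, since $C\neq\emptyset$, so they form a packing. Its residual set $J_C$ is the closure of the union of their boundaries, hence $J_C=\Lambda$. Finally, $\lambda(\Gamma_C)=\lambda(C)$ by Theorem \ref{thm:sullivan}.
\end{proof}

The next lemma is a well-known use of residual finiteness, compare \cite{Mi}. The bound on $h$ cannot be dropped, as hyperplanes in one orbit may be asymptotic in a cusp.

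\begin{lemma}\label{lem:separate}
For each $R>0$ there is a torsion-free normal subgroup $N\subseteq G$ of finite index with the following property. If $h(x)\leq R$, then no two distinct hyperplanes in $\cA$ within distance $R$ of $x$ lie in the same $N$-orbit.
\end{lemma}
\begin{proof}
The group $G$ acts cocompactly on $\{h\leq R\}$, and $\cA$ is locally finite. So the pairs $(H,H')$ of distinct hyperplanes within distance $R$ of a common point of $\{h\leq R\}$ fall into finitely many $G$-orbits. The products $r_Hr_{H'}\neq1$ therefore lie in finitely many conjugacy classes of $G$. As $G$ is finitely generated and linear, it has a torsion-free normal subgroup $N$ of finite index that contains none of them. If such a pair satisfied $H'=gH$ with $g\in N$, then $r_Hr_{H'}=(r_Hgr_H^{-1})g^{-1}\in N$, a contradiction.
\end{proof}

We can now show that cutting along a single orbit has a small effect. It is essential that the estimate does not depend on which cuts have already been made.

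\begin{proposition}\label{prop:cut}
For each $\eps>0$ there is a torsion-free subgroup $G_\eps\subseteq G$ of finite index with the following property. Let $G'\subseteq G_\eps$ have finite index, let $\cS\subseteq\cA$ be $G'$-invariant, and let $\cF$ be a $G'$-orbit in $\cA\setminus\cS$. Then every $\cS$-chamber $C$ contains an $(\cS\cup\cF)$-chamber $C'$ with
\[
\lambda(C')\leq\lambda(C)+\eps.
\]
\end{proposition}
\begin{proof}
Choose $T>0$ with $\pi^2/(2T^2)\leq\eps$, and let $G_\eps$ be the group given by Lemma \ref{lem:separate} for $R=T+2$. Each hyperplane in $\cF$ lies in $C$ or is disjoint from it. Let $\cF_C$ be the set of those lying in $C$. If $\cF_C=\emptyset$ we take $C'=C$, so suppose that $\cF_C\neq\emptyset$.

Let $\mu$ be the least value of $\lambda(C')$ over the $(\cS\cup\cF)$-chambers $C'\subseteq C$. It is attained by Lemma \ref{lem:chamber}, and $\mu\leq d-1$ by (\ref{eq:range}). Let $\rho$ be the distance to the union of the hyperplanes in $\cF_C$. Let $\theta(u)$ be $0$ for $u\leq1$, be $\pi/2$ for $u\geq T+1$, and be affine in between. The functions
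\[
\chi_1=\sin\theta(h),\qquad\chi_2=\cos\theta(h)\cos\theta(\rho),\qquad\chi_3=\cos\theta(h)\sin\theta(\rho)
\]
are $\Gamma_C$-invariant and their squares add up to $1$. As $h$ and $\rho$ are $1$-Lipschitz,
\[
\sum_{i=1}^3|\nabla\chi_i|^2=|\nabla\theta(h)|^2+\cos^2\theta(h)\,|\nabla\theta(\rho)|^2\leq\frac{\pi^2}{2T^2}\leq\eps.
\]
Let $f$ be a compactly supported Lipschitz function on $\HH/\Gamma_C$. We claim that $\cR(\chi_if)\geq\mu$ whenever $\chi_if\neq0$.

The function $\chi_1f$ is supported in $\{h\geq1\}$. On the open set $\{h>0\}$ the function $e^h$ is a positive eigenfunction with eigenvalue $d-1$, by Lemma \ref{lem:eigen}. So $\cR(\chi_1f)\geq d-1\geq\mu$ by Lemma \ref{lem:positive}.

The function $\chi_2f$ has compact support in the open set $U=\{h<R,\ \rho<R\}$. By Lemma \ref{lem:separate}, each point of the preimage of $U$ in $\HH$ is within distance $R$ of exactly one hyperplane in $\cF_C$. Hence $\rho$ is locally the distance to a single hyperplane, and $(\cosh\rho)^{1-d}$ is a smooth positive eigenfunction on $U$ with eigenvalue $d-1$. Again $\cR(\chi_2f)\geq d-1\geq\mu$.

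The function $\chi_3f$ is supported in $\{\rho\geq1\}$. It is therefore a finite sum of functions with disjoint supports, each compactly supported in some $E/\Gamma_E$, where $E$ is an $\cF_C$-chamber and $\Gamma_E$ is its stabiliser in $\Gamma_C$. Such a function extends by zero to $\HH/\Gamma_E$, so its Rayleigh quotient is at least $\lambda(\Gamma_E)$. The faces of $E$ lie in $C$, so the convex set $C'=E\cap C$ is nonempty, and it is an $(\cS\cup\cF)$-chamber. It is preserved by $\Gamma_E$, whence $\lambda(\Gamma_E)\geq\lambda(\Gamma_{C'})\geq\mu$. This proves the claim.

Lemma \ref{lem:ims} now gives $\mu\leq\cR(f)+\eps$ for every $f\neq0$. Taking the infimum we find that $\mu\leq\lambda(C)+\eps$.
\end{proof}

\section{Break points: proof of Theorem \ref{thm:main}}
Fix a point $o$ in the interior of $\Omega$. For $H\in\cA$ let $B_H\subset\Sp^d$ be the open ball cut off by $H$ on the side away from $o$. Any two of these balls are nested or disjoint, and by local finiteness each lies in only finitely many others. For $\cS\subseteq\cA$ let $C(\cS)$ be the $\cS$-chamber containing $o$. Its faces correspond to the maximal balls among the $B_H$ with $H\in\cS$, so
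\[
J_{C(\cS)}=\Sp^d\setminus\bigcup_{H\in\cS}B_H.
\]
We abbreviate $\delta(\cS)=\delta(C(\cS))$ and $\lambda(\cS)=\lambda(C(\cS))$. Then $\delta(\emptyset)=d$ and $\delta(\cA)=\delta(\cP)$, and
\begin{equation}\label{eq:monotone}
\cS\subseteq\cT\mbox{\quad implies\quad}\delta(\cT)\leq\delta(\cS).
\end{equation}

\begin{definition}
A set $\cT\subseteq\cA$ is {\em periodic} if it is invariant under a subgroup of finite index in $G$. It is {\em dominant} if $\delta(C)\leq\delta(\cT)$ for every $\cT$-chamber $C$. A {\em break point for $s$} is a pair $(\cS,\cT)$ of periodic sets such that $\cS\subseteq\cT$, the set $\cT$ is dominant, and
\[
\delta(\cT)<s\leq\delta(\cS).
\]
\end{definition}

Dominance is needed because Proposition \ref{prop:cut} does not say which chamber $C'$ it produces.

\begin{lemma}\label{lem:break}
If $(\cS,\cT)$ is a break point for $s$ and $\eps>0$, then there is a break point $(\cS',\cT')$ for $s$ with
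\[
\cS\subseteq\cS'\subseteq\cT'\subseteq\cT\mbox{\qquad and\qquad}\lambda(\cT')\leq\lambda(\cS')+\eps.
\]
\end{lemma}
\begin{proof}
Let $G'\subseteq G_\eps$ be a subgroup of finite index preserving $\cS$ and $\cT$, and put $\cT_0=\cT$. If $C(\cT_j)$ has a face $H_j\notin\cS$, we choose one and set $\cT_{j+1}=\cT_j\setminus G'H_j$. All these sets are $G'$-invariant and contain $\cS$. As $\cT/G'$ is finite, we arrive at an index $n$ for which every face of $C(\cT_n)$ lies in $\cS$. Then $C(\cT_n)=C(\cS)$, so $\delta(\cT_n)\geq s$.

We show by induction that every $\cT_j$-chamber is a $\cT$-chamber or a $G'$-translate of $C(\cT_j)$. This is clear for $j=0$. Let $C$ be a $\cT_{j+1}$-chamber. If $C$ contains $gH_j$ for some $g\in G'$, then $C=gC(\cT_{j+1})$, because $H_j\subset C(\cT_{j+1})$. Otherwise $C$ is a $\cT_j$-chamber with no face in $G'H_j$. It is then not a translate of $C(\cT_j)$, so it is a $\cT$-chamber.

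Every $\cT$-chamber $C$ satisfies $\delta(C)\leq\delta(\cT)\leq\delta(\cT_j)$, so each $\cT_j$ is dominant. Choose $j$ with $\delta(\cT_j)<s\leq\delta(\cT_{j+1})$, and put $\cS'=\cT_{j+1}$ and $\cT'=\cT_j$. This is a break point for $s$. By Proposition \ref{prop:cut} there is a $\cT'$-chamber $C'$ with $\lambda(C')\leq\lambda(\cS')+\eps$, and $\lambda(\cT')\leq\lambda(C')$ by dominance.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
It is enough to consider $\delta(\cP)<s<d$. All $\cA$-chambers are congruent, so $(\emptyset,\cA)$ is a break point for $s$. Repeated use of Lemma \ref{lem:break} gives break points $(\cS_k,\cT_k)$ for $s$ with
\[
\cS_1\subseteq\cS_2\subseteq\ldots\subseteq\cT_2\subseteq\cT_1\mbox{\qquad and\qquad}\lambda(\cT_k)\leq\lambda(\cS_k)+1/k.
\]
The number $\ell(s)$ lies between $\lambda(\cS_k)$ and $\lambda(\cT_k)$, and $\ell$ is continuous and strictly decreasing on $[d-1,d]$. Hence $\delta(\cS_k)\to s$ and $\delta(\cT_k)\to s$. The sets $\cT_k$ are periodic and nonempty, so assertion (i) follows from Lemma \ref{lem:chamber}.

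Now let $\cS_\infty=\bigcup_k\cS_k$. Then $\cS_k\subseteq\cS_\infty\subseteq\cT_k$ for all $k$, and (\ref{eq:monotone}) gives $\delta(\cS_\infty)=s$. As $s<d$, the set $J_{C(\cS_\infty)}$ has empty interior. The balls cut off by the faces of $C(\cS_\infty)$ therefore form a packing of dimension $s$, which proves (ii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:interval}]
If $\cQ$ is drawn from the superpacking of $\cP$, then its own superpacking is contained in that of $\cP$, because $r_H\in G$ for all $H\in\cA$. So $\cQ$ is superintegral if $\cP$ is. In each of the three cases Theorem \ref{thm:main}(i) now shows that the closure of $\DS(\mathfrak C)$ contains $[\delta(\cP),d]$ for every $\cP\in\mathfrak C$. These intervals are nontrivial by Theorem \ref{thm:sullivan}.
\end{proof}

\section{Reflection groups: proof of Theorem \ref{thm:plane}}
From now on $d=2$, so $\ell(s)\leq1$ for all $s$. A {\em Coxeter polyhedron} is a finite-sided convex polyhedron $Y\subseteq\HH^3$, possibly of infinite volume, whose dihedral angles are submultiples of $\pi$. We call the planes containing its faces {\em mirrors}. The group $W_Y$ generated by the reflections in the mirrors has $Y$ as a fundamental domain. So $\lambda(W_Y)$ is the infimum of the Rayleigh quotients $\cR_Y(f)$ of compactly supported Lipschitz functions on $Y$, with no condition on $\partial Y$.

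\begin{lemma}\label{lem:local}
For each $\eps>0$ there is an $R>0$ such that every Coxeter polyhedron $Y$ carries a nonzero Lipschitz function $f$, supported in an open ball of radius $R$, with $\cR_Y(f)\leq\lambda(W_Y)+\eps$.
\end{lemma}
\begin{proof}
Let $\chi(u)=\cos(\pi u/2)$ for $|u|\leq1$ and $\chi(u)=0$ otherwise. Then $\sum_j\chi(u-j)^2=1$, and $\sum_j\chi'(u-j)^2=\pi^2/4$ almost everywhere. Choose $T>0$ with $3\pi^2/(4T^2)\leq\eps/2$, and put $w_j=Te^{(j+1)T}$. In upper half-space coordinates define
\[
\chi_{jkl}(x,y,t)=\chi\left(\frac{\ln t}{T}-j\right)\chi\left(\frac{x}{w_j}-k\right)\chi\left(\frac{y}{w_j}-l\right)\mbox{\qquad for }j,k,l\in\mathbb Z.
\]
The squares of these functions add up to $1$. The length of the hyperbolic gradient is $t$ times that of the Euclidean one, and $t/w_j\leq1/T$ on the support of $\chi_{jkl}$. So each of the three coordinates contributes at most $\pi^2/(4T^2)$ to $\sum|\nabla\chi_{jkl}|^2$. The supports are compact and mutually congruent, so they lie in balls of a radius $R$ that depends only on $T$. Now apply Lemma \ref{lem:ims} to a function whose Rayleigh quotient is at most $\lambda(W_Y)+\eps/2$.
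\end{proof}

Let $Y'\supseteq Y$ be obtained by discarding the mirrors that miss the ball in Lemma \ref{lem:local}. In our applications $Y'$ is again a Coxeter polyhedron. It agrees with $Y$ inside the ball, so $f$ extends by zero to $Y'$, and
\begin{equation}\label{eq:local}
\lambda(W_{Y'})\leq\cR_Y(f)\leq\lambda(W_Y)+\eps.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:plane}]
Cases (a) and (b) and the last assertion follow from Theorem \ref{thm:main} applied to the Apollonian packing. For case (c) it suffices, by Corollary \ref{cor:interval}, to find convex cocompact packings $\cP_m$ with $\limsup_m\delta(\cP_m)\leq\dA$.

Place four equal discs on $\Sp^2$, centred at the vertices of a regular tetrahedron, and remove from $\HH^3$ the half-spaces that they span. For $4\leq m\leq\infty$ choose the radius so that the remaining polyhedron $Y_m$ has all dihedral angles equal to $\pi/m$. For $m=\infty$ the discs are mutually tangent, and the limit set of $W_{Y_\infty}$ is the Apollonian gasket. For finite $m$, the polyhedron $Y_m$ is a regular tetrahedron with hyperideal vertices. Any three of its mirrors have a common perpendicular plane, and truncation along these four planes leaves a compact polyhedron. The $W_{Y_m}$-orbit of the four discs cut off by these planes is a convex cocompact packing $\cP_m$, whose residual set is the limit set of $W_{Y_m}$.

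Fix $\eps>0$, and let $f_m$ be the function on $Y_m$ given by Lemma \ref{lem:local}, with support in the ball $B(x_m,R)$. If this ball meets at most two mirrors, their reflections generate a finite group, and (\ref{eq:local}) gives $\lambda(W_{Y_m})+\eps\geq1\geq\ell(\dA)$.

For the remaining $m$ the points $x_m$ stay in a compact subset of $\HH^3$. Indeed, an accumulation point in $\Sp^2$ would lie on three of the four limiting circles, and there is no such point. On a fixed large ball the mirrors of $Y_m$ converge smoothly to the pairwise disjoint mirrors of $Y_\infty$. Hence a $(1+o(1))$-bi-Lipschitz map transports $f_m$ to a compactly supported function on $Y_\infty$, and
\[
\lambda(W_{Y_m})+\eps\geq\cR_{Y_m}(f_m)\geq(1-o(1))\ell(\dA).
\]
As $\eps$ is arbitrary, $\liminf_m\lambda(W_{Y_m})\geq\ell(\dA)$. Theorem \ref{thm:sullivan} now gives $\limsup_m\delta(\cP_m)\leq\dA$.
\end{proof}

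\section{Polyhedral packings: proof of Theorem \ref{thm:poly}}\label{sec:poly}
For a finite family $\cD$ of at least three pairwise disjoint open discs in $\Sp^2$, let $Y_\cD$ be the complement of the half-spaces that they span. Write $W_\cD$ for its reflection group and $\delta(\cD)=\delta(W_\cD)$. We call $\cD$ {\em separated} if the closures of the discs are disjoint.

Let $\Pi$ be a convex polyhedron in $\mathbb R^3$ or, equivalently, a $3$-connected plane graph. The primal-dual form of the Koebe--Andreev--Thurston theorem \cite{BS} provides disjoint open discs $B_v$, indexed by the vertices, and disjoint open discs $D_F$, indexed by the faces, with the following properties. Two vertex discs, or two face discs, are tangent precisely when the vertices, or the faces, are adjacent. For each edge the two points of tangency coincide, and there the vertex circles cross the face circles at right angles. If $v$ does not lie on $F$, then $B_v$ and $D_F$ are disjoint.

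Let $\cD(\Pi)$ be the family of face discs. The {\em polyhedral packing} of $\Pi$ is the orbit of the vertex discs under $W_{\cD(\Pi)}$. Its residual set is the limit set of this group \cite{KN}, so its dimension is $\delta(\cD(\Pi))$.

We begin with the upper bound. The comparison with Schottky groups used here is that of \cite{PS}.

\begin{lemma}\label{lem:schottky}
Every family $\cD$ satisfies $\delta(\cD)\leq\dS$. For each $0<s<\dS$ there is a separated family $\cD$ with $\delta(\cD)=s$.
\end{lemma}
\begin{proof}
Let $\sigma$ be the supremum of $\delta(\cD)$ over the separated families. For a fixed compactly supported Lipschitz function $f$ on $\HH^3$, the quotient $\cR_{Y_\cD}(f)$ is continuous in $\cD$ where it is defined. So $\lambda(W_\cD)$ is upper semicontinuous in $\cD$. Shrinking the discs slightly, we see that $\lambda(W_\cD)\geq\ell(\sigma)$ for every family $\cD$. The Apollonian group shows that $\sigma\geq\dA>1$, and therefore $\delta(\cD)\leq\sigma$ for every $\cD$.

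If $\cD$ is separated, the orientation-preserving subgroup of $W_\cD$ is a classical Schottky group, so $\sigma\leq\dS$. Conversely, a classical Schottky group $\Gamma$ has a fundamental domain $Y_\cD$ with $\cD$ separated. Restricting functions to $Y_\cD$ gives $\lambda(\Gamma)\geq\lambda(W_\cD)\geq\ell(\sigma)$. Thus $\sigma=\dS$.

Nearby separated families have reflection groups that are conjugate by quasiconformal maps with dilatation close to $1$. So $\delta(\cD)$ is continuous on separated families. It tends to $0$ as the discs shrink to their centres, and the second assertion follows from the intermediate value theorem.
\end{proof}

Note that $\dS>\dA$. Indeed, adding a fifth disc to four mutually tangent ones enlarges the limit set, and hence strictly increases the critical exponent by \cite{DOP}.

We call a separated family $\cD$ {\em packable} if there is a polyhedron $\Pi$ such that $\cD\subseteq\cD(\Pi)$ and all faces whose discs are not in $\cD$ are triangles. The next lemma is a version for reflection groups of a theorem of Brooks \cite{Br}. We deduce it from two lemmas of Rodin and Sullivan \cite{RS} about discs with disjoint interiors in the plane. The {\em ring lemma} says that if a disc of radius $r$ is surrounded by a closed chain of $k$ discs tangent to it, then each of these has radius at least $c_kr$, with $c_k>0$ depending only on $k$. The {\em hexagonal packing lemma} says that if a disc is surrounded by $n$ generations of the regular hexagonal tangency pattern, then the ratio of its radius to that of any neighbour tends to $1$, uniformly, as $n\to\infty$.

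\begin{lemma}\label{lem:packable}
Every separated family $\cD=\{D_1,\ldots,D_m\}$ is a limit of packable families of $m$ discs.
\end{lemma}
\begin{proof}
First let $V\subset\mathbb C$ be a connected finite union of closed cells of a regular hexagonal tiling, with $m$ boundary curves $\gamma_1,\ldots,\gamma_m$. We claim that the interior of $V$ is conformally equivalent to the exterior of a separated family that is a limit of packable ones.

Divide each hexagon into six equilateral triangles, and each of these into $n^2$ smaller ones, where $n\geq2$. Each small triangle meets $\partial V$ in at most a vertex or an edge. The small triangles and the $m$ complementary regions of $V$ are therefore the faces of a $3$-connected plane graph $\Pi_n$. Let $B_v$ be its vertex discs, and let $D_{j,n}$ be the disc of the face bounded by $\gamma_j$. These $m$ faces are pairwise disjoint, so $\{D_{1,n},\ldots,D_{m,n}\}$ is packable.

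Attach to $V$ a mirror copy of $V$ along each $\gamma_j$. The interior $\tilde V$ of the resulting surface is a planar Riemann surface, which contains $V$ and does not depend on $n$. It inherits a triangulation in which every interior vertex has degree $6$, except for the corners of $V$, which have degree $4$ or $8$. The discs $B_v$, together with their reflections in the circles $\partial D_{j,n}$, realise this triangulation by tangencies. Here we use that $B_v$ is its own reflection in $\partial D_{j,n}$ when $v\in\gamma_j$.

Apply a M\"obius transformation so that $\infty$ lies outside the closures of these discs and of their triangular interstices. Sending each vertex to the centre of its disc, and extending affinely over the triangles, gives an embedding $f_n\colon\tilde V\to\mathbb C$. We may assume that it preserves orientation and takes the values $0$ and $1$ at the centres of two fixed hexagons of $V$.

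By the ring lemma there is a constant $K$ such that, on any relatively compact open subset of $\tilde V$, the maps $f_n$ are $K$-quasiconformal for large $n$. So a subsequence converges locally uniformly to a quasiconformal embedding $f$, see \cite[Chapter II, Section 5]{LV}. By the hexagonal packing lemma the dilatation of $f_n$ tends to $1$ locally uniformly away from the finitely many corners. Hence $f$ is conformal.

The image under $f_n$ of each edge of $\gamma_j$ contains a point of tangency, which lies on $\partial D_{j,n}$. Since $f_n\to f$ uniformly on $\gamma_j$, every Hausdorff limit of the circles $\partial D_{j,n}$ contains the Jordan curve $f(\gamma_j)$. Thus $f(\gamma_j)$ is a circle, and $\partial D_{j,n}\to f(\gamma_j)$. As $0\notin D_{j,n}$, the discs $D_{j,n}$ converge to the complementary discs of $f(V)$. This proves the claim.

Now normalise $\cD$ so that $\infty\in D_1$, and let $U$ be the complement of the closures of its discs. Fix $z_0\in U$. Take the cells of a hexagonal tiling of mesh $1/k$ that lie in $U$, keep the component of their union that contains $z_0$, and fill in each complementary region that contains none of the $D_j$. Call the result $V_k$. Every compact subset of $U$ lies in the interior of $V_k\subset U$ for large $k$. In particular $V_k$ has exactly $m$ boundary curves for large $k$.

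By the claim there is a conformal map $g_k$ from the interior of $V_k$ onto the exterior of a family $\cD_k$ that is a limit of packable ones. We normalise by $g_k(z)=(z-z_0)^{-1}+O(z-z_0)$. The $g_k$ then form a normal family, and the discs of $\cD_k$ lie in a fixed bounded set. Along a subsequence $g_k$ converges to a conformal embedding $g$ of $U$, and the closed discs converge to discs or points. These limits are pairwise disjoint, as they are enclosed by the images under $g$ of disjoint circles drawn closely around the $D_j$. By the kernel theorem \cite[Chapter V]{Go}, $g(U)$ is their complement. None of them is a point, since $U$ has no punctures. By Koebe's uniqueness theorem \cite[Chapter V]{Go}, a conformal map between finitely connected circle domains is a M\"obius transformation. So $g$ is M\"obius and $g^{-1}(\cD_k)\to\cD$.
\end{proof}

The triangular faces of a polyhedron also contribute to the dimension of its packing. We now show that their contribution can be reduced to that of the Apollonian gasket.

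\begin{proposition}\label{prop:dilute}
If $\cD$ is packable and $\delta(\cD)>\dA$, then there are polyhedra $\Pi_n$ with $\delta(\cD(\Pi_n))\to\delta(\cD)$.
\end{proposition}
\begin{proof}
Let $\Pi_0$ be a polyhedron showing that $\cD$ is packable. Call a face {\em free} if its disc is not in $\cD$. Obtain $\Pi_{n+1}$ from $\Pi_n$ by placing a new vertex in each free triangle and joining it to the three corners. Geometrically, we inscribe a new vertex disc in the interstice of the triangle, and replace its face disc by three smaller discs inside it. All other discs stay where they are. So $\cD\subseteq\cD(\Pi_n)$, and the group $W_n=W_{\cD(\Pi_n)}$ satisfies
\begin{equation}\label{eq:upper}
\lambda(W_n)\leq\lambda(W_\cD).
\end{equation}
The three vertex discs of a free face $F$ of $\Pi_0$ determine an Apollonian packing. All mirrors descending from $F$ are mirrors of reflections in the corresponding Apollonian group. That group is discrete, and different generations have different mirrors. So the mirrors of the free faces of $\Pi_n$ leave every compact subset of $\HH^3$ as $n\to\infty$.

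Fix $\eps>0$, and let $B(x_n,R)$ be the ball that Lemma \ref{lem:local} provides for $W_n$. Let $W_n'$ be generated by the reflections in those mirrors of $Y_{\cD(\Pi_n)}$ that meet this ball. We claim that
\begin{equation}\label{eq:claim}
\delta(W_n')\leq\delta(\cD)\mbox{\qquad for all large }n.
\end{equation}
The inequality certainly holds if all these mirrors come from a single face of $\Pi_0$, since then $W_n'$ is finite or lies in an Apollonian group. Suppose that it fails along a subsequence. We may assume that $x_n$ converges to some $\xi\in\HH^3\cup\Sp^2$.

If $\xi\in\HH^3$, then for large $n$ the ball meets no mirror of a free face, so $W_n'\subseteq W_\cD$. If $\xi\in\Sp^2$, then for large $n$ the ball only meets mirrors coming from faces $F$ of $\Pi_0$ with $\xi\in\overline{D_F}$. There are at most two such faces, and it remains to treat the case where there are two.

In that case $\xi$ is also the point of tangency of two vertex discs. Choose upper half-space coordinates $(z,t)$ in which $\xi=\infty$, the two vertex discs are $\{\pm\mathrm{Im}\,z>1\}$, and the two face discs are $\{\pm\mathrm{Re}\,z>a\}$ with $a>0$. If the right-hand face is free, then its descendants in $\cD(\Pi_n)$ are the half-plane $\{\mathrm{Re}\,z>a+2n\}$ and discs contained in the unit discs centred at $a+2k+1\pm i$, for $0\leq k<n$. The left-hand face is symmetric. So each of the two faces contributes one vertical mirror, and possibly some hemispheres contained in $\{|\mathrm{Im}\,z|\leq2,\ t\leq1\}$.

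If $B(x_n,R)$ meets no hemisphere, then $W_n'$ is generated by at most two reflections, and $\delta(W_n')\leq1/2$. Suppose instead that it meets a hemisphere for infinitely many $n$, say on the right. Write $x_n=(z_n,t_n)$. For these $n$ the numbers $t_n$ and $|\mathrm{Im}\,z_n|$ are bounded above and $\mathrm{Re}\,z_n$ is bounded below. As $x_n\to\infty$, it follows that $\mathrm{Re}\,z_n\to+\infty$. The hyperbolic distance from $x_n$ to the half-space $\{\mathrm{Re}\,z\leq-a\}$ then tends to infinity, so eventually the ball only meets mirrors from the right-hand face. In every case we have a contradiction, which proves (\ref{eq:claim}).

By (\ref{eq:local}) and (\ref{eq:claim}) we have $\lambda(W_n)+\eps\geq\lambda(W_n')\geq\lambda(W_\cD)$ for large $n$. Together with (\ref{eq:upper}) this shows that $\lambda(W_n)\to\lambda(W_\cD)$. Since $\delta(\cD)>1$, Theorem \ref{thm:sullivan} gives $\delta(W_n)\to\delta(\cD)$.
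\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:poly}]
By Lemma \ref{lem:schottky} no polyhedral packing has dimension greater than $\dS$. Let $\dA<s<\dS$. The same lemma gives a separated family $\cD$ with $\delta(\cD)=s$. By Lemma \ref{lem:packable} and the continuity of $\delta$ on separated families, there are packable families $\cD'$ with $\delta(\cD')>\dA$ and $\delta(\cD')$ arbitrarily close to $s$. Each $\delta(\cD')$ is a limit of dimensions of polyhedral packings by Proposition \ref{prop:dilute}, and hence so is $s$.
\end{proof}

\section{Final remarks and open problems}
Corollary \ref{cor:interval} describes each of the three closed dimension spectra up to a single number, its left endpoint. Our arguments do not compute that number. For $d=2$ they only show that it is at most $\dA$. For $d\geq3$ we do not know whether the three classes have the same left endpoint. The convex cocompact examples in Section 5 come from filling cusps, which has no counterpart for hyperbolic manifolds of higher dimension.

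Between the polyhedral and the Kleinian circle packings lie the crystallographic packings of \cite{KN}, whose symmetry groups are generated by reflections. Their dimensions are dense in $[\dA,\dS]$ by Theorem \ref{thm:poly}. Are they also dense in $[\dS,2]$? By Lemma \ref{lem:local} the dimension of such a packing is nearly determined by the mirrors meeting one ball of bounded radius, so the method of Section 3 is unlikely to apply. The same question can be asked for packings that are both crystallographic and superintegral. Here the deformations in Section 6 are not available either, as they do not preserve integrality.

\end{document}
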